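\documentclass[journal,11pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Coded Caching with Subpolynomial Subpacketization and Almost Constant Delivery Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how finely files must be split in a cache-aided network with $K$ users, each of which can store a fixed fraction of the library. For every fixed $i$, we construct a nonlinear scheme that splits each file into $K^{o(1)}$ packets and serves all demands with at most $\log^{(i)}K$ file transmissions, where $\log^{(i)}$ is the $i$-fold iterated logarithm. We then show that nonlinearity is necessary: in every linear scheme with at least $K$ files, the product of rate and subpacketization is $\Omega(K^{1/3})$. The construction also applies to decentralized placement, and to interference networks with or without channel knowledge at the transmitters.
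\end{abstract}

\section{Introduction}
Coded caching promises a delivery time that does not grow with the number of users. If each of $K$ users stores a fraction $\mu$ of the library, then a broadcast of about $(1-\mu)/\mu$ files satisfies all demands \cite{MN14}. The same is true for decentralized placement \cite{MN15}, and this rate is optimal within a factor of about two for large libraries \cite{YMA}. In wireless networks, the same mechanism makes the degrees-of-freedom (DoF) grow linearly with $K$ \cite{NMA,HND,PJC}.

These schemes split each file into a number of packets that is exponential in $K$. This number is called the subpacketization, and it has been regarded as a central limitation of coded caching since \cite{SJTLD}. Efforts to reduce it have concentrated on uncoded placement and linear delivery, with subpacketization linear in $K$ as the usual target. That target is natural. If users cache the same packet positions of every file, some position is missed by $(1-\mu)K$ users, and $(1-\mu)K$ packets must be sent when their demands differ. We show that general codes can go far below it.

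\subsection{The Considered Cache-Aided Network}
Our starting point is the network of Piovano, Joudeh and Clerckx \cite{PJC}. It has caches at both ends and two parallel subchannels, only one of which comes with channel state information at the transmitters (CSIT). They determine the DoF within a constant factor under uncoded placement and one-shot linear delivery, and ask what happens without these restrictions. We address this question when the subpacketization is limited. The gain that scales with $K$ comes from multicasting, so we work on the shared link and return to the wireless network in Section~\ref{sec:related}.

\subsection{Main Results and Contributions}
\subsubsection{Nonlinear Schemes}
For every fixed $\mu$ and $i$, we achieve a rate $R$ and a subpacketization $F$ with
\[
R\le \log^{(i)}K \quad\text{and}\quad F=K^{o(1)} .
\]
The main step is a transformation that starts from graphs with many large induced matchings and takes an arbitrary root of the subpacketization that they provide. The loss in rate depends only on the root, on $\mu$ and on the quality of the graphs. Caches hold sums modulo $2$, while the broadcast adds such sums modulo $3$. The second step is a construction of suitable graphs.

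\subsubsection{Linear Schemes}
We prove that every linear scheme with at least $K$ files has $RF=\Omega(K^{1/3})$. The bound allows coded placement across files, and encoders and decoders that depend arbitrarily on the demands.

\subsubsection{Related Works}
Schemes with uncoded placement are commonly described by placement delivery arrays \cite{YCTC}; see \cite{CWWC,WPCWC} for recent designs. Such arrays cannot combine constant rate with $F=O(K)$ \cite{SZG}. The closest earlier result is that of Shanmugam, Tulino and Dimakis \cite{STD}, who obtained $R=K^{\delta}$ with $F=K$ from the Ruzsa--Szemer\'edi graphs of \cite{AMS}. The graphs of Fischer \emph{et al.} \cite{FLN}, refined in \cite{GKK}, lead to constant rate with $F=K^{O(\log\log K)}$. Additional transmitters also reduce subpacketization \cite{LE}, whereas we need only one.

Several ideas are borrowed. The use of two characteristics in index coding is due to Lubetzky and Stav \cite{LS}, and rests on the constructions of Frankl and Wilson \cite{FW} and Alon \cite{Alon}. A related use in cryptography is \cite{LVW}. Our product of graphs along an error-correcting code follows the spirit of \cite{AMS}. Our graphs, like those of \cite{FLN}, separate matchings by linear statistics. The converse is an encoding argument, in the spirit of the minrank bound of \cite{GRW}.

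\section{Problem Setting}
A server holds $N$ files $W_1,\dots,W_N$ of $F$ bits each and is connected to $K$ users by an error-free shared link. A scheme for $F$-bit files extends to files of $F$ packets of any length by acting on each bit position separately, so $F$ is the subpacketization. We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$.

\subsection{Placement Phase}
Each user stores a function of the library with at most $\mu NF$ bits, where $\mu\in(0,1)$. In \emph{centralized} placement these functions are designed jointly. In \emph{decentralized} placement each user draws its function independently from a common distribution.

\subsection{Delivery Phase}
User $k$ requests $W_{d_k}$. As usual, the demands and the placement functions are then known to all. The server broadcasts at most $RF$ bits, and every user must recover its file without error, for all demands and all file contents.

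A scheme is \emph{linear} if the files are vectors over a finite field, and the caches and the broadcast for each demand vector are linear functions of the library over that field. We still measure $F$ in bits.

\subsection{Delivery Time and DoF}
The rate $R$ is the delivery time, in units of the time needed to send one file. In accordance with \cite{PJC}, the corresponding DoF is $K(1-\mu)/R$.

\section{Main Results}
We state the achievability results first and the converse second. The proofs follow in Sections~\ref{sec:transfer}--\ref{sec:converse} and the appendices.

\subsection{Nonlinear Schemes}
\begin{theorem}\label{th:main}
Fix $\mu\in(0,1)$ and an integer $i\ge1$. For all sufficiently large $K$ and every $N$, there is a centralized scheme with
\[
R\le\log^{(i)}K \quad\text{and}\quad F\le K^{2/\log^{(i+2)}K}=K^{o(1)} .
\]
There is also a decentralized scheme with $F=K^{o(1)}$ that achieves $R\le\log^{(i)}K$ with probability at least $1-1/K$ over the placement.
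\end{theorem}

Theorem~\ref{th:main} follows from a general transformation. An \emph{$(n,c)$-graph} is a bipartite graph with sides $U,V$ of equal size $S\le n^c$, made of $n$ matchings with at least $S/c$ edges each, in which no edge of one matching has both ends covered by another. We write matching $\kappa$ as a bijection $\pi_\kappa:V_\kappa\to U_\kappa$. The last condition then reads
\begin{equation}\label{eq:induced}
\kappa\ne\kappa',\ z\in V_\kappa\cap V_{\kappa'}\ \Longrightarrow\ \pi_{\kappa'}(z)\notin U_\kappa .
\end{equation}

\begin{theorem}\label{th:transfer}
There is an absolute constant $C$ with the following property. Let $\mu,\epsilon\in(0,1)$, let $c\ge1$ be an integer, and suppose that an $(n,c)$-graph exists for every $2\le n\le K$. Then for every $N$ there is a centralized scheme with
\[
R\le A \quad\text{and}\quad F\le A K^{\epsilon},\qquad\text{where } A=2^{(Cc^2/(\epsilon\mu))^7}.
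\]
\end{theorem}

For fixed $\mu$ and $\epsilon$, the rate depends on $K$ only through $c$. If $(n,c)$-graphs exist for one constant $c$ and all $n$, a question discussed in \cite[Sec.~6.2]{CF}, then Theorem~\ref{th:transfer} gives constant rate with $F=O(K^\epsilon)$ for every $\epsilon>0$. We do not prove that they do. The construction of \cite{FLN} gives $c=O(\log\log K)$, and Lemma~\ref{lem:graphs} below reduces this to any fixed iterated logarithm.

\subsection{Linear Schemes}
\begin{theorem}\label{th:linear}
Every linear scheme with $R\le(1-\mu)N/4$ satisfies
\[
K\le \frac{12}{(1-\mu)^2}\,(RF)^2\,\big(RF+\log(2K)\big).
\]
In particular, for fixed $\mu$ and $N\ge K$, every linear scheme has $RF=\Omega(K^{1/3})$.
\end{theorem}

Thus, for $N\ge K$ and $F=K^{o(1)}$, linear schemes achieve a DoF of at most $K^{2/3+o(1)}$, while nonlinear schemes achieve at least $(1-\mu)K/\log^{(i)}K$.

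\subsection{Related Setups}\label{sec:related}
Consider the network of \cite{PJC} with $K$ receivers and a fixed number $K_{\mathrm T}$ of transmitters, each able to store at least a fraction $1/K_{\mathrm T}$ of the library. Split each file into $K_{\mathrm T}$ parts and give one part of every file to each transmitter. The transmitters take turns to run the scheme of Theorem~\ref{th:main} on their parts, multicasting over both subchannels. This achieves a DoF of at least $(1-\mu)K/\log^{(i)}K$ with $K^{o(1)}$ packets per file. It uses no CSIT, so it works for every division of the bandwidth between the subchannels.

\section{The Transformation: Proof of Theorem \ref{th:transfer}}\label{sec:transfer}
Users are named by words of length $s$. The placement provides parities that reveal a file bit to user $k$ if its name has a specified letter, and are already known to $k$ otherwise. Tensor products of these parities cancel one part of the interference, and a short code over $\F_3$ cancels the rest. This leaves a much smaller number of multicast messages, which a conventional caching scheme delivers.

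\subsection{Preliminaries}
We use three lemmas, proved in Appendix~\ref{app:aux}. Let $\Delta(x,x')$ denote the Hamming distance, and $x_T$ the restriction of $x$ to the positions in $T$. The first lemma is the identity behind \cite{FW}.

\begin{lemma}\label{lem:FW}
Let $q$ be a power of a prime $p$, and let $s\ge1$. There are coefficients $\gamma_T\in\F_p$ such that, for all words $x,x'$ of length $s$ over any alphabet,
\[
\one[q\mid\Delta(x,x')]=\sum_{T\subseteq[s],\,|T|<q}\gamma_T\,\one[x_T=x'_T]\qquad\text{in }\F_p .
\]
\end{lemma}

\begin{lemma}\label{lem:select}
Suppose that an $(n,c)$-graph exists, and let $I\ge1$ be an integer. There are sets $Y,\Lambda$ with $|Y|\le(2In^c)^2$ and $|\Lambda|\le I|Y|$, linear maps $P_\kappa:\F_2^Y\to\F_2^\Lambda$, subsets $Y_{\kappa,i}\subseteq Y$ and maps $r_{\kappa,i}:Y_{\kappa,i}\to\Lambda$, for $\kappa\in[n]$ and $i\in[I]$, such that:
\begin{enumerate}
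\item for each $\kappa$, the set $\bigcup_i Y_{\kappa,i}$ misses at most a fraction $2c/I$ of $Y$;
\item if $y\in Y_{\kappa,i}\cap Y_{\kappa',i}$, then $(P_\kappa w)\big(r_{\kappa',i}(y)\big)=\one[\kappa=\kappa']\,w(y)$ for all $w\in\F_2^Y$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:outer}
Let $\Theta$ be a finite set, let $\tau\ge1$ be an integer, and put $t=2c\tau$. Suppose that an $(n_1,c)$-graph exists for $n_1=4^c\lceil|\Theta|^{1/\tau}\rceil$. There is a set $\mathcal B$ with $|\mathcal B|\le 8^{c^2t}|\Theta|^{2c^2}$, and there are subsets $\mathcal C_\theta\subseteq\mathcal B$, $\theta\in\Theta$, of density at most $e^{-\tau/4}$, with the following property. For any messages $X_\theta\in\F_3^{\mathcal B}$, a broadcast of at most $2^t|\mathcal B|$ symbols of $\F_3$ allows each $X_\theta$ to be recovered by anyone who knows all the messages on $\mathcal C_\theta$.
\end{lemma}

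Let $a$ be the least power of $2$ that is at least $C_0c^2/(\epsilon\mu)$, where $C_0$ is a large absolute constant. We prove $R\le2^{a^7}$ and $F\le2^{a^7}K^\epsilon$. We may assume $K>2^{a^7}$, since otherwise the server can send all requested files. Set
\[
s=a^3,\qquad D=a-1,\qquad I=a^6,\qquad \nu=12\log a,\qquad \tau=8a^5,
\]
and let $b$ be the power of $3$ with $a^2<b\le3a^2$. Note that $ab>s$.

Let $n$ be the least power of $3$ with $n^s\ge K$, so $n\le3K^{1/s}$. Identify $[n]$ with a vector space $\mathcal A$ over $\F_3$, and name the users by distinct words $k=(k_1,\dots,k_s)\in\mathcal A^s$. Apply Lemma~\ref{lem:select} with these $n$ and $I$.

Let $q_2$ and $q_3$ be the least powers of $2$ and $3$ that exceed $\sqrt\nu$. Apply Lemma~\ref{lem:FW} to binary words of length $\nu$, and use one coordinate for each set $T$ and each assignment on $T$. This takes at most $(2\nu+1)^{3\sqrt\nu}\le a$ coordinates. Hence there are vectors $u(z),v(z)\in\F_3^a$ and $\bar u(z),\bar v(z)\in\F_2^a$, for $z\in\{0,1\}^\nu$, such that
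\begin{equation}\label{eq:mv}
\langle v(z'),u(z)\rangle=\one[q_3\mid\Delta(z,z')],\qquad
\langle \bar v(z),\bar u(z')\rangle=\one[q_2\mid\Delta(z,z')].
\end{equation}
Both products equal $1$ if $z=z'$. Since $q_2q_3>\nu$, at least one of them vanishes if $z\ne z'$.

\subsection{Placement Phase}
\subsubsection{The Basic Cache}
Let $\mathcal X=(\{0,1\}^\nu)^s$ and $\Xi=\mathcal X\times Y$. Write $w\in\F_2^\Xi$ as $(w_x)_{x\in\mathcal X}$ with $w_x\in\F_2^Y$. For $x\in\mathcal X$ and $l\in[s]$, define
\begin{align}
\omega_x(k)&=\sum_{l'=1}^s u(x_{l'})\otimes k_{l'}\ \in\mathcal A^a,\nonumber\\
\lambda_{x,l}(k)&=\sum_{l'\ne l}\langle v(x_l),u(x_{l'})\rangle\,k_{l'}
=\langle v(x_l),\omega_x(k)\rangle-k_l\ \in\mathcal A .\label{eq:label}
\end{align}
An \emph{$l$-line} is a set of $2^\nu$ points of $\mathcal X$ that agree outside position $l$. The basic cache of user $k$ consists of
\begin{equation}\label{eq:cache}
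\sum_{x\in\mathcal L}\bar u(x_l)\otimes P_{\lambda_{x,l}(k)}w_x
\qquad\text{for every $l$ and every $l$-line }\mathcal L,
\end{equation}
together with the bits $w_x(y)$ such that $y\notin\bigcup_iY_{\lambda_{x,l}(k),i}$ for some $l$. Let $Z_k$ be the space of linear functionals of $w$ spanned by these bits. Then
\begin{equation}\label{eq:size}
\frac{\dim Z_k}{|\Xi|}\le\frac{saI}{2^\nu}+\frac{2cs}{I}\le\frac{2}{a^2}.
\end{equation}

For $\xi=(x,y)\in\Xi$, define $\iota_\xi(k)\in\{0,\dots,I\}^s$ as follows. Its $l$-th entry is the least $i$ with $y\in Y_{\lambda_{x,l}(k),i}$, or $0$ if there is none. Call users $j,k$ \emph{$\xi$-equivalent} if $\omega_x(j)=\omega_x(k)$ and $\iota_\xi(j)=\iota_\xi(k)$. Let $f_\xi$ be the functional $w\mapsto w_x(y)$.

\begin{lemma}\label{lem:compare}
For every $\xi\in\Xi$, user $j$ and $l\in[s]$, there is a functional $f_{\xi,j,l}$ such that every user $k$ that is $\xi$-equivalent to $j$ satisfies
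\[
f_{\xi,j,l}\equiv\one[k_l=j_l]\,f_\xi \pmod{Z_k}.
\]
\end{lemma}
\begin{proof}
Let $\xi=(x,y)$ and $\omega=\omega_x(j)$, and let $i$ be the $l$-th entry of $\iota_\xi(j)$. If $i=0$, then $f_\xi\in Z_k$ for every equivalent $k$, and we take $f_{\xi,j,l}=0$.

Suppose $i\ge1$. Let $\mathcal N$ be the set of points $x'\ne x$ on the $l$-line through $x$ with $\langle\bar v(x_l),\bar u(x'_l)\rangle=1$. For $x'\in\mathcal N$, \eqref{eq:mv} gives $\langle v(x'_l),u(x_l)\rangle=0$. Hence every equivalent $k$ has
\[
\lambda_{x',l}(k)=\sum_{l'\ne l}\langle v(x'_l),u(x_{l'})\rangle k_{l'}=\langle v(x'_l),\omega\rangle ,
\]
which does not depend on $k$. Contracting \eqref{eq:cache} with $\bar v(x_l)$ therefore shows that $k$ knows
\[
P_{\lambda_{x,l}(k)}w_x+G(w),\qquad\text{where } G(w)=\sum_{x'\in\mathcal N}P_{\langle v(x'_l),\omega\rangle}w_{x'} .
\]
Let $f_{\xi,j,l}$ be the coordinate $r_{\lambda_{x,l}(j),i}(y)$ of $G(w)$. Modulo $Z_k$, it equals the same coordinate of $P_{\lambda_{x,l}(k)}w_x$. By Lemma~\ref{lem:select}, this is $\one[\lambda_{x,l}(k)=\lambda_{x,l}(j)]\,w_x(y)$. By \eqref{eq:label}, the two labels are equal exactly when $k_l=j_l$.
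\end{proof}

\subsubsection{Tensor Power}
A \emph{block} is a vector in $\F_2^{\Xi^D}$. Its functionals form the $D$-th tensor power of the space of functionals on $\F_2^\Xi$. Let $\bar Z_k$ be spanned by the tensors with at least one factor in $Z_k$. By \eqref{eq:size}, $\bar Z_k$ has relative dimension at most $2D/a^2\le\mu/2$.

For $\boldsymbol\xi=(\xi_1,\dots,\xi_D)$, let $f_{\boldsymbol\xi}=f_{\xi_1}\otimes\dots\otimes f_{\xi_D}$, which reads bit $\boldsymbol\xi$ of the block. Write $j\sim_{\boldsymbol\xi}k$ if $j$ and $k$ are $\xi_h$-equivalent for every $h\in[D]$. For $T=\{l_1<\dots<l_g\}\subseteq[s]$ with $g\le D$, put
\[
f_{\boldsymbol\xi,j,T}=f_{\xi_1,j,l_1}\otimes\dots\otimes f_{\xi_g,j,l_g}\otimes f_{\xi_{g+1}}\otimes\dots\otimes f_{\xi_D}.
\]
If $j\sim_{\boldsymbol\xi}k$, Lemma~\ref{lem:compare} gives $f_{\boldsymbol\xi,j,T}\equiv\one[k_T=j_T]f_{\boldsymbol\xi}$ modulo $\bar Z_k$. Set $\chi_{\boldsymbol\xi,j}=\sum_T\gamma_Tf_{\boldsymbol\xi,j,T}$, with the coefficients of Lemma~\ref{lem:FW} for $p=2$ and $q=a$. Then
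\begin{equation}\label{eq:chi}
\chi_{\boldsymbol\xi,j}\equiv\one[a\mid\Delta(j,k)]\,f_{\boldsymbol\xi}\pmod{\bar Z_k}
\qquad\text{whenever } j\sim_{\boldsymbol\xi}k .
\end{equation}

\subsubsection{The Complete Cache}
For $\mathbf x=(x^1,\dots,x^D)\in\mathcal X^D$ and $T\subseteq[s]$ with $|T|<b$, define the \emph{role} of user $k$ as
\[
\theta_{\mathbf x,T}(k)=\big(\omega_{x^1}(k),\dots,\omega_{x^D}(k),\,k_T\big).
\]
After padding with zeros, all roles lie in $\Theta=\mathcal A^{4a^2}$. There are at most $2^{\nu sD+s}\le2^{a^5}$ pairs $(\mathbf x,T)$. It is essential that this number does not depend on $n$.

Apply Lemma~\ref{lem:outer} to $\Theta$ and $\tau$, which is allowed since $n_1\le8^cn\le K$. Each file $W_d$ consists of blocks $W_{d,\beta}$, $\beta\in\mathcal B$. From every file, user $k$ stores
\begin{itemize}
\item the values of a basis of $\bar Z_k$ on every block, and
\item the entire block $\beta$, whenever $\beta\in\mathcal C_{\theta_{\mathbf x,T}(k)}$ for some $(\mathbf x,T)$.
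\end{itemize}
The stored fraction is at most $\mu/2+2^{a^5}e^{-2a^5}\le\mu$.

\subsection{Delivery Phase}
For a bit $z$, let $[z]_3\in\{0,1\}\subset\F_3$ denote the same value read in $\F_3$. This is the only nonlinear operation in the encoder. For $\boldsymbol\xi\in\Xi^D$, let $\mathbf x$ be the tuple of its $\mathcal X$-components, and let $\iota_{\boldsymbol\xi}(j)=(\iota_{\xi_h}(j))_{h\in[D]}$.

For every $\boldsymbol\xi$, every $\iota\in\{0,\dots,I\}^{sD}$ and every $T$ with $|T|<b$, the server forms the messages
\[
X^{\boldsymbol\xi,\iota,T}_\theta(\beta)=\sum_{j:\ \iota_{\boldsymbol\xi}(j)=\iota,\ \theta_{\mathbf x,T}(j)=\theta}\big[\chi_{\boldsymbol\xi,j}(W_{d_j,\beta})\big]_3,
\qquad\theta\in\Theta,\ \beta\in\mathcal B,
\]
and sends the broadcast of Lemma~\ref{lem:outer} for them. A user who stores block $\beta$ of every file can compute all messages at $\beta$. Hence user $k$ recovers the message with $\iota=\iota_{\boldsymbol\xi}(k)$ and $\theta=\theta_{\mathbf x,T}(k)$, for every $\boldsymbol\xi$ and $T$.

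User $k$ adds these messages over $T$, with the coefficients of Lemma~\ref{lem:FW} for $p=3$ and $q=b$. For each $\boldsymbol\xi$ and $\beta$, the result is
\[
\sum_{j\sim_{\boldsymbol\xi}k}\one[b\mid\Delta(j,k)]\,\big[\chi_{\boldsymbol\xi,j}(W_{d_j,\beta})\big]_3 .
\]
If $j\ne k$ and $b\mid\Delta(j,k)$, then $a\nmid\Delta(j,k)$, because $0<\Delta(j,k)\le s<ab$. By \eqref{eq:chi}, $\chi_{\boldsymbol\xi,j}\in\bar Z_k$, so user $k$ can compute this term and subtract it. What remains is the bit $\chi_{\boldsymbol\xi,k}(W_{d_k,\beta})$. By \eqref{eq:chi} with $j=k$, it differs from bit $\boldsymbol\xi$ of $W_{d_k,\beta}$ by a known value. Thus user $k$ recovers its file.

\subsection{Achievable Rate and Subpacketization}
We have $F=|\Xi|^D|\mathcal B|$ and $t=16ca^5$. With two bits per symbol of $\F_3$,
\[
R\le2\,(I+1)^{sD}\,2^s\,2^t\le2^{a^7}.
\]
Moreover,
\[
F\le2^{\nu sD}(2In^c)^{2D}\,8^{c^2t}\,n^{8a^2c^2}
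\le2^{2a^5+48c^3a^5}\,\big(3K^{1/a^3}\big)^{10a^2c^2}
\le2^{a^7}K^{\epsilon},
\]
where the last step uses $10c^2/a\le\epsilon$ and the fact that $a$ is large. Theorem~\ref{th:transfer} follows with $C=2C_0$.

\section{Almost Constant Rate: Proof of Theorem \ref{th:main}}
The remaining ingredient is the following lemma, proved in Appendix~\ref{app:graphs}.

\begin{lemma}\label{lem:graphs}
Fix an integer $L\ge1$. For all sufficiently large $K$, an $(n,\lceil\log^{(L)}K\rceil)$-graph exists for every $2\le n\le K$.
\end{lemma}

\subsection{Centralized Setting}
Take $c=\lceil\log^{(i+2)}K\rceil$ and $\epsilon=1/c$ in Theorem~\ref{th:transfer}. For large $K$,
\[
\log A=(Cc^3/\mu)^7\le2^{c-1}\le\log^{(i+1)}K .
\]
Hence $R\le\log^{(i)}K$ and $F\le AK^{1/c}\le K^{2/c}$.

\subsection{Decentralized Setting}
Take the centralized scheme for $K^3$ users, with $i+1$ in place of $i$. Each of the $K$ actual users picks one of its $K^3$ caches uniformly at random. The choices are distinct with probability at least $1-1/K$. In that case the server assigns the first file to each absent user and runs the centralized delivery, at rate at most $\log^{(i+1)}(K^3)\le\log^{(i)}K$. Otherwise it sends all requested files.

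\section{Linear Schemes: Proof of Theorem \ref{th:linear}}\label{sec:converse}
Let the field be $\F_q$. Let the library have $n$ symbols and the broadcast $r\ge1$ symbols, so that $r\log q\le RF$ and $r\le(1-\mu)n/4$. Let $Z_k\subseteq\F_q^n$ be the space of functionals cached by user $k$, with $\dim Z_k\le\mu n$.

Each user $k$ picks a symbol $i_k\in[n]$, uniformly and independently, and requests the file that contains it. Let $X\in\F_q^{r\times n}$ be the resulting encoding matrix. Since decoding is error-free, there are row vectors $b_k\in\F_q^r$ with
\begin{equation}\label{eq:dec}
b_kX\in e_{i_k}+Z_k ,
\end{equation}
where $e_i$ is the $i$-th unit vector.

Put $\theta=(1-\mu)n/(4r)$. For a subspace $H\subseteq\F_q^{r\times n}$, call a row vector $b$ \emph{light} for $k$ if $\dim\big((bH+Z_k)/Z_k\big)\le\theta$. Start with $H=\F_q^{r\times n}$. As long as some $b_k$ is not light for $k$, add $(k,b_k)$ to a list and replace $H$ by $\{X'\in H:b_kX'\in Z_k\}$. Each step lowers $\dim H$ by more than $\theta$, so the list has at most $\sigma=rn/\theta=4r^2/(1-\mu)$ entries.

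Now fix a possible list. It determines the final $H$. Condition on the symbols picked by the listed users, and choose by a fixed rule a matrix $X_0$ that satisfies \eqref{eq:dec} for these users. If there is none, the list cannot occur. If the list does occur, then $X\in X_0+H$, and every unlisted user $k$ has
\[
e_{i_k}\in G_k:=Z_k+\operatorname{rowspace}(X_0)+\sum_{b\text{ light for }k}bH .
\]
The light vectors are spanned by at most $r$ of them, so
\[
\dim G_k\le\mu n+r+r\theta\le(1+\mu)n/2 .
\]
The spaces $G_k$ do not depend on the symbols picked by the unlisted users. Hence the list occurs with probability at most $((1+\mu)/2)^{K-\sigma}$.

There are at most $(2Kq^r)^\sigma$ lists, and one of them always occurs. Since $\log\frac{2}{1+\mu}\ge\frac{1-\mu}{2}$, we obtain
\[
K\le\sigma+\frac{2\sigma}{1-\mu}\big(RF+\log(2K)\big)\le\frac{12r^2}{(1-\mu)^2}\big(RF+\log(2K)\big).
\]
As $r\le RF$, this proves the first claim. The second follows, because $R>(1-\mu)N/4$ implies $RF=\Omega(K)$ when $N\ge K$.

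\section{Conclusions}
Almost all of the coded caching gain is available with $K^{o(1)}$ packets per file, at every fixed cache fraction, and only nonlinear codes can obtain it. At this subpacketization, linearity costs a polynomial factor in DoF on the shared link.

The result is asymptotic, and its constants are far too large for practical use. We have not obtained a constant rate, although Theorem~\ref{th:transfer} shows that graphs with a constant $c$ would give one with $F=O(K^\epsilon)$. We also leave open whether a rate close to $(1-\mu)/\mu$ is possible with $F=K^{o(1)}$.

\appendices
\section{Proofs of Lemmas \ref{lem:FW}, \ref{lem:select} and \ref{lem:outer}}\label{app:aux}
\subsection{Proof of Lemma \ref{lem:FW}}
The sum $\sum_{h<q}(-1)^h\binom{\Delta}{h}$ is the coefficient of $z^{q-1}$ in the power series $(1-z)^{\Delta-1}$. Modulo $p$ and $z^q$ we have $(1-z)^q=1$, so in $\F_p$ this coefficient depends only on $\Delta \bmod q$. It equals $1$ for $\Delta=0$ and $0$ for $0<\Delta<q$. Now substitute
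\[
\binom{\Delta(x,x')}{h}=\sum_{|T|=h}\ \prod_{l\in T}\big(1-\one[x_l=x'_l]\big)
\]
and expand.

\subsection{Proof of Lemma \ref{lem:select}}
Take $I$ disjoint copies of the graph, so that its sides have size $S$ with $I\le S\le In^c$. Choose a prime $p\in[S,2S]$ and regard $V$ as a subset of $\F_p$. Let $Y=\F_p^2$ and $\Lambda=[I]\times U\times\F_p$, and define
\[
Y_{\kappa,i}=\{y:y_1+iy_2\in V_\kappa\},\qquad r_{\kappa,i}(y)=\big(i,\pi_\kappa(y_1+iy_2),y_2\big).
\]
For fixed $\kappa$, the map $(i,y)\mapsto r_{\kappa,i}(y)$ is injective. Let $P_\kappa w$ equal $w(y)$ at $r_{\kappa,i}(y)$ and zero at all other coordinates. The second property follows from \eqref{eq:induced}.

For uniform $y$, the values $y_1+iy_2$, $i\in[I]$, are uniform and pairwise independent. So the number of $i$ with $y\in Y_{\kappa,i}$ has mean at least $I/(2c)$ and variance at most its mean. Chebyshev's inequality gives the first property.

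\subsection{Proof of Lemma \ref{lem:outer}}
A greedy choice gives at least $n_1^\tau/2^t\ge|\Theta|$ words in $[n_1]^t$, any two of which agree in fewer than $\tau$ positions. Identify $\Theta$ with a set of such words. Let $\mathcal B=U^t$, so that $|\mathcal B|\le n_1^{ct}\le8^{c^2t}|\Theta|^{2c^2}$. Put
\[
T(\theta,\beta)=\{h\in[t]:\beta_h\in U_{\theta_h}\},\qquad \mathcal C_\theta=\{\beta:|T(\theta,\beta)|<\tau\}.
\]
For uniform $\beta$, the mean of $|T(\theta,\beta)|$ is at least $2\tau$. The Chernoff bound gives the stated density.

To each pair $(\theta,\beta)$ with $\beta\notin\mathcal C_\theta$, assign the word in $(U\cup V)^t$ obtained from $\beta$ by replacing $\beta_h$ with $\pi_{\theta_h}^{-1}(\beta_h)$ for all $h\in T(\theta,\beta)$. For each of the $2^t|\mathcal B|$ words, broadcast the sum of the symbols $X_\theta(\beta)$ assigned to it.

Suppose that distinct pairs $(\theta,\beta)$ and $(\theta',\beta')$ receive the same word. Then $\theta\ne\theta'$, and they have a common set $T$. For $h\notin T$ we have $\beta'_h=\beta_h\notin U_{\theta_h}$. For $h\in T$ with $\theta_h\ne\theta'_h$, \eqref{eq:induced} gives $\beta'_h\notin U_{\theta_h}$. Hence $|T(\theta,\beta')|<\tau$, that is, $\beta'\in\mathcal C_\theta$. All other terms of the sum that contains $X_\theta(\beta)$ can therefore be subtracted.

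\section{Proof of Lemma \ref{lem:graphs}}\label{app:graphs}
Notation in this appendix is local. We fix $L$ and let $m\to\infty$, and implied constants may depend on $L$. We construct at least $2^m$ matchings of size $\Omega(S)$ that satisfy \eqref{eq:induced}, with
\begin{equation}\label{eq:goal}
\log S=O\big(m\log^{(L+1)}m\big).
\end{equation}
Taking $m=\lceil\log n\rceil$ proves the lemma for all $n$ above a constant. For the remaining $n$, use $n$ disjoint edges.

The matchings are indexed by data on the leaves of a tree. Every node of the tree has a linear statistic. An edge pushes this statistic up on one set of coordinates and pulls it back on another, except at the root, where there is no pull. If an edge of one matching had both ends in another, the two indices would have to disagree on the pull set of each node along a path to the root, which is impossible.

\subsection{The Tree and Its Labels}
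For $0\le\ell<L$, let $N_\ell$ be the largest power of $2$ not exceeding $\log^{(\ell+1)}m$, and let $N_L=1$. Consider the ordered tree with $N_\ell$ nodes at level $\ell$, in which each node at level $\ell\ge1$ has $s_\ell=N_{\ell-1}/N_\ell$ consecutive children. Put
\[
n_0=8\lceil m/N_0\rceil,\qquad J_0=[n_0],\qquad J_\ell=J_{\ell-1}\times[8s_\ell],\qquad n_\ell=|J_\ell| .
\]
Then $N_\ell n_\ell=O(m)$. We also write $N_{-1}=n_0$.

By the Gilbert--Varshamov bound, for every $s$ there is a code $\{\pm1\}^s\to\{\pm1\}^{8s}$ of relative distance at least $1/8$. An \emph{index} $j$ assigns a word in $\{\pm1\}^{n_0/8}$ to each leaf, so there are between $2^m$ and $2^{O(m)}$ indices. It gives each node $u$ at level $\ell$ a label $(c_{u,a}(j))_{a\in J_\ell}\in\{\pm1\}^{J_\ell}$, as follows. The label of a leaf is the encoding of its word. For a node $v$ at level $\ell\ge1$ and $a\in J_{\ell-1}$, the part of its label on $\{a\}\times[8s_\ell]$ is the encoding of the $s_\ell$ signs $c_{u,a}(j)$ of its children $u$.

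Define the constants
\[
\theta_0=\tfrac18,\qquad \theta_{\ell+1}=\theta_\ell^3/640,\qquad \eta=\theta_L^3/160,\qquad B=\lceil1+5/\eta\rceil .
\]
Let $p_0=1$ and $p_\ell=N_{\ell-1}^5/\sqrt{n_{\ell-1}}$ for $\ell\ge1$. Let $D_\ell=N_\ell\sqrt{n_\ell}$, and define step sizes by
\begin{equation}\label{eq:balance}
p_\ell n_\ell\,\delta_\ell^+=D_\ell\quad(\ell\le L),\qquad p_{\ell+1}n_\ell\,\delta_\ell^-=D_\ell\quad(\ell<L),
\end{equation}
with $\delta_L^-=0$. Then
\begin{equation}\label{eq:steps}
\delta_0^+=\frac{N_0}{\sqrt{n_0}},\qquad \delta_\ell^-=N_\ell^{-4}\ \ (\ell<L),\qquad \tfrac13N_{\ell-1}^{-6}\le\delta_\ell^+\le N_{\ell-1}^{-4}\ \ (\ell\ge1).
\end{equation}

\subsection{Starts and Ends}
There is one \emph{register} $(\ell,a)$ for each level $\ell$ and each $a\in J_\ell$, with values in $\mathbb R/2\pi\mathbb Z$. A random \emph{start} consists of the following independent choices:
\begin{itemize}
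\item a uniform value $y^0_{\ell,a}$ for each register;
\item for each node $v$ at level $\ell\ge1$, a set $T_v\subseteq J_{\ell-1}$ that contains each element independently with probability $p_\ell$.
\end{itemize}
The push set of a node $u$ at level $\ell$ is $A_u^+=T_u\times[8s_\ell]$ if $\ell\ge1$, and $A_u^+=J_0$ if $\ell=0$. Its pull set is $A_u^-=T_v$, where $v$ is the parent of $u$. The pull set of the root is empty.

Given a start and an index $j$, register $(\ell,a)$ takes $N_\ell$ steps. If $u$ is the $g$-th node at level $\ell$, then step $g$ is
\begin{equation}\label{eq:move}
y^g_{\ell,a}=y^{g-1}_{\ell,a}+\Delta_{u,a}B^{-g}\cos\varphi_{u,a},\qquad \varphi_{u,a}=B^gy^{g-1}_{\ell,a},
\end{equation}
where
\[
\Delta_{u,a}=c_{u,a}(j)\big(\delta_\ell^+\one[a\in A_u^+]-\delta_\ell^-\one[a\in A_u^-]\big).
\]
By \eqref{eq:steps}, the sum of $|\Delta_{u,a}|$ over the steps of one register is $o(1)$. Each step is a diffeomorphism of the circle with derivative $1-\Delta_{u,a}\sin\varphi_{u,a}$. Let $y_{\ell,a}$ denote the final value.

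Let $[\cdot]$ round a register at level $\ell$ to the nearest multiple of $2\pi/Q_\ell$, where $Q_\ell=(2B)^{N_\ell}N_{\ell-1}^7$. The \emph{end} reached by $j$ is the tuple of all $[y_{\ell,a}]$. Let $V$ be the set of all tuples of rounded values, and let $S=|V|$. Since $\log N_{\ell-1}=O(N_\ell)$ for $\ell<L$,
\[
\log S=\sum_\ell n_\ell\log Q_\ell=O(m)+O(m\log N_{L-1}),
\]
which gives \eqref{eq:goal}. Also $S\ge2^m$.

For the $g$-th node $u$ at level $\ell$ and an index $k$, define
\[
\alpha_u(k)=\sum_{a\in J_\ell}c_{u,a}(k)\sin\big(B^g[y^{g-1}_{\ell,a}]\big),\qquad
\beta_u(k)=\sum_{a\in J_\ell}c_{u,a}(k)\sin\big(B^gz_{\ell,a}\big).
\]
Here $\alpha_u(k)$ is a function of the start, computed with the steps of $k$ itself, and $\beta_u(k)$ is a function of the end $z\in V$.

A start is \emph{accepted} by $k$ if $|\alpha_u(k)|\le3\eta D_\ell$ at every non-root node and $-\eta D_L\le\alpha_u(k)\le0$ at the root. An end is \emph{accepted} by $k$ if $|\beta_u(k)|\le\eta D_\ell$ at every non-root node and $\beta_u(k)\ge(\frac12-3\eta)D_L$ at the root.

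\subsection{The Ends Are Spread Out}
Fix $j$, and let $\rho$ be the density of the final register values with respect to the uniform distribution. We claim that $\int\rho^2=O(1)$. By the Cauchy--Schwarz inequality on each rounding cell, this implies
\begin{equation}\label{eq:spread}
\sum_{z\in V}\Pr[j\text{ reaches }z]^2=O(1/S).
\end{equation}

Call each event $\{a\in T_v\}$ a \emph{coin}. Group the registers and coins into $n_0$ \emph{fibers} according to the $J_0$-component of $a$. The fibers are independent. It therefore suffices to show that the density $\bar\rho$ of one fiber satisfies $\|\bar\rho-1\|_2=O(n_0^{-1/2})$.

For fixed steps, the density of a fiber is $\prod_{u,a}(1-\Delta_{u,a}\sin\varphi_{u,a})^{-1}$, where the phases are found by running \eqref{eq:move} backwards from the final values. If $\sigma=\sum_{u,a}|\Delta_{u,a}|\le1/2$, this density has two properties.
\begin{enumerate}
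\item It equals $1+\sum_{u,a}\Delta_{u,a}\sin(B^gy_{\ell,a})+O(\sigma^2)$, because $\varphi_{u,a}$ is within $\sigma$ of $B^gy_{\ell,a}$.
\item Changing the steps by a total of $\varepsilon$, within this range, changes it by $O(\varepsilon)$. Indeed, the inverse of step $g$ has Lipschitz constant $(1-|\Delta_{u,a}|)^{-1}$ in the register value and at most $2B^{-g}$ in $\Delta_{u,a}$. So $y^{g-1}_{\ell,a}$ changes by $O(\varepsilon B^{-g})$, and each phase by $O(\varepsilon)$.
\end{enumerate}

Put $\varepsilon=N_0^7/\sqrt{n_0}$, and note that $\varepsilon^2=o(n_0^{-1/2})$. A fiber has $O(N_0)$ coins $E$, whose probabilities $p_E$ sum to $O(\varepsilon)$. The pushes of the leaves, which always take place, have total size at most $\varepsilon$. A coin of a node at level $\ell$ causes steps of total size at most $9s_\ell N_{\ell-1}^{-4}\le9N_{\ell-1}^{-3}$. So the density is at most $2^{h+1}$ when $h$ coins occur, and outcomes with two or more coins contribute $O(\varepsilon^2)$ to $\bar\rho$.

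Let $\rho_0$ be the density produced by the pushes of the leaves alone, and $\rho_E$ the density produced by the steps of coin $E$ alone. By the second property,
\[
\bar\rho=\rho_0+\sum_Ep_E(\rho_E-1)+O(\varepsilon^2).
\]
Expand $\rho_0$ and each $\rho_E$ by the first property. At a non-root node $u$, the coefficient of $c_{u,a}(j)\sin(B^gy_{\ell,a})$ is $p_\ell\delta_\ell^+-p_{\ell+1}\delta_\ell^-$, which is zero by \eqref{eq:balance}. At the root, there remain $n_L/n_0$ orthogonal terms with coefficient $n_L^{-1/2}$. Their sum has norm at most $n_0^{-1/2}$.

For a coin $E$ of a node $v$ at level $\ell$, the remainder in $\rho_E$ is $O(N_{\ell-1}^{-6})$. It has mean zero and depends only on the registers that $E$ moves. The $n_{\ell-1}/n_0$ coins of $v$ in the fiber move disjoint sets of registers, so their remainders are orthogonal. Summing over the nodes at level $\ell$, the remainders contribute a norm of at most
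\[
N_\ell\,p_\ell\sqrt{n_{\ell-1}/n_0}\cdot O(N_{\ell-1}^{-6})=O(n_0^{-1/2}).
\]
This proves the claim.

\subsection{Regular Starts}
Call a start \emph{regular} for $j$ if two conditions hold for every push set and every non-root pull set $A_u^\pm$. First, $\delta_\ell^\pm|A_u^\pm|=(1+o(1))D_\ell$. Second, the empirical distribution function of the phases $\varphi_{u,a}$, $a\in A_u^\pm$, is uniformly within $o(1)$ of that of the uniform distribution.

With error terms that tend to zero slowly enough, a start is regular with probability $1-o(1)$. Indeed, there are $O(\log m)$ sets, each of expected size at least $\sqrt{n_0}$. Given the sets, the phases of one node are independent and have densities $1+o(1)$. The Chernoff--Hoeffding bounds then give both conditions.

Fix a regular start and follow the steps of $j$. For the $g$-th node $u$ at level $\ell$, put
\[
\zeta_{u,a}=c_{u,a}(j)\Big(\sin\big(B^g[y_{\ell,a}]\big)-\sin\big(B^g[y^{g-1}_{\ell,a}]\big)\Big).
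\]
We claim that, for large $m$,
\begin{equation}\label{eq:drift}
\sum_{a\in J_\ell}\Big|\zeta_{u,a}-\big(\delta_\ell^+\one[a\in A_u^+]-\delta_\ell^-\one[a\in A_u^-]\big)\cos^2\varphi_{u,a}\Big|\le\eta D_\ell .
\end{equation}
Registers that never move contribute zero. For the others there are three sources of error.
\begin{itemize}
\item By \eqref{eq:steps}, $O(N_\ell D_\ell N_{\ell-1}^6)$ registers move. Rounding costs at most $2\pi B^{N_\ell}/Q_\ell$ for each, which is $o(D_\ell)$ in total.
\item Step $g$ changes the unrounded sine by $\Delta_{u,a}\cos^2\varphi_{u,a}+O(\Delta_{u,a}^2)$. The quadratic terms sum to $o(D_\ell)$.
\item A later step $g'$, belonging to a node $u'$, changes it by at most $B^{g-g'}|\Delta_{u',a}|$. These changes sum to at most $(2+o(1))D_\ell/(B-1)\le\eta D_\ell/2$.
\end{itemize}
This proves \eqref{eq:drift}.

By regularity, the push and the pull each contribute $(\frac12+o(1))D_\ell$ to the sum of the main terms, with opposite signs. Since $\beta_u(j)-\alpha_u(j)=\sum_a\zeta_{u,a}$ at the end reached by $j$,
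\begin{equation}\label{eq:own}
\big|\beta_u(j)-\alpha_u(j)-\tfrac12D_L\one[u\text{ is the root}]\big|\le2\eta D_\ell .
\end{equation}

\subsection{Large Matchings}
Call a start \emph{useful} for $j$ if it is regular for $j$, and $j$ accepts both the start and the end that it reaches. We show that this has probability $\Omega(1)$.

For a uniform end, $\beta_u(j)$ has mean zero and variance at most $n_\ell$. By Chebyshev's inequality, some non-root condition on the end fails with probability at most $\sum_{\ell<L}1/(\eta^2N_\ell)=o(1)$. By \eqref{eq:spread} and the Cauchy--Schwarz inequality, this probability is also $o(1)$ for the end reached by $j$.

At the root, $\alpha_u(j)$ is a sum of $n_L=D_L^2$ independent bounded variables with mean zero and variance $1/2$. By the central limit theorem, it lies in $[-\eta D_L,0]$ with probability $\Omega(1)$. For a regular start, all remaining conditions then follow from \eqref{eq:own}.

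Let $q_z$ be the probability that the start is useful for $j$ and that $j$ reaches $z$. Then $\sum_zq_z=\Omega(1)$ and $\sum_zq_z^2=O(1/S)$. So at least half of this mass lies on ends with $q_z=O(1/S)$.

Let $U$ consist of $S$ independent random starts. The expected number of distinct ends that $j$ reaches from its useful starts in $U$ is
\[
\sum_z\big(1-(1-q_z)^S\big)\ge\tfrac12\sum_z\min\{1,Sq_z\}=\Omega(S).
\]
Changing one start changes this number by at most one. By the bounded differences inequality, it is $\Omega(S)$ except with probability $e^{-\Omega(S)}$. Since $S\ge2^m$, one choice of $U$ works for all $2^{O(m)}$ indices. For each $j$, join each such end to one useful start from which $j$ reaches it. This is a matching of size $\Omega(S)$, and $j$ accepts all of its vertices.

\subsection{Proof of \eqref{eq:induced}}
Suppose that an edge of the matching of $j$ has both ends accepted by an index $k\ne j$. Let $u_0$ be the first leaf at which $j$ and $k$ differ, and let $u_\ell$ be its ancestor at level $\ell$. Put
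\[
H_\ell=\{a\in J_\ell:c_{u_\ell,a}(j)\ne c_{u_\ell,a}(k)\}.
\]

Fix $\ell$ and write $u=u_\ell$. All nodes that precede $u$ at level $\ell$ have the same labels under $j$ and $k$. So $\alpha_u(j)$ and $\alpha_u(k)$ are computed from the same register values, and
\[
2\sum_{a\in H_\ell}\zeta_{u,a}=\big(\beta_u(j)-\alpha_u(j)\big)-\big(\beta_u(k)-\alpha_u(k)\big)\le6\eta D_\ell .
\]
The inequality follows from \eqref{eq:own} and acceptance by $k$, both at the root and at the other nodes. Together with \eqref{eq:drift}, it gives
\begin{equation}\label{eq:transfer}
\delta_\ell^+\sum_{a\in H_\ell\cap A_u^+}\cos^2\varphi_{u,a}\le\delta_\ell^-\,|H_\ell\cap A_u^-|+4\eta D_\ell .
\end{equation}

We show by induction that $H_\ell$ contains at least a fraction $\theta_\ell$ of $A_{u_\ell}^+$. For $\ell=0$ this is the distance of the code. Assume it for $\ell$. By regularity, at most a fraction $\theta_\ell/3+o(1)$ of $A_u^+$ has $|\cos\varphi_{u,a}|<\theta_\ell/3$. So the left side of \eqref{eq:transfer} is at least $\theta_\ell^3D_\ell/20$. Since $4\eta\le\theta_\ell^3/40$,
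\begin{equation}\label{eq:pull}
\delta_\ell^-\,|H_\ell\cap A_u^-|\ge\theta_\ell^3D_\ell/40 .
\end{equation}
If $\ell<L$, it follows that $H_\ell$ contains at least a fraction $\theta_\ell^3/80$ of $A_u^-=T_{u_{\ell+1}}$. For each such $a$, the two labels of $u_{\ell+1}$ differ on at least $1/8$ of $\{a\}\times[8s_{\ell+1}]$. This proves the statement for $\ell+1$.

Thus \eqref{eq:pull} holds at $\ell=L$, where the pull set is empty. This contradiction proves \eqref{eq:induced} and completes the proof of Lemma~\ref{lem:graphs}.

\begin{thebibliography}{99}
\bibitem{MN14} M.~A. Maddah-Ali and U.~Niesen, ``Fundamental limits of caching,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~5, 2014.
\bibitem{MN15} M.~A. Maddah-Ali and U.~Niesen, ``Decentralized coded caching attains order-optimal memory-rate tradeoff,'' \emph{IEEE/ACM Trans. Netw.}, vol.~23, no.~4, 2015.
\bibitem{YMA} Q.~Yu, M.~A. Maddah-Ali, and A.~S. Avestimehr, ``Characterizing the rate-memory tradeoff in cache networks within a factor of 2,'' arXiv:1702.04563, 2017.
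\bibitem{NMA} N.~Naderializadeh, M.~A. Maddah-Ali, and A.~S. Avestimehr, ``Fundamental limits of cache-aided interference management,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~5, 2017.
\bibitem{HND} J.~Hachem, U.~Niesen, and S.~N. Diggavi, ``Degrees of freedom of cache-aided wireless interference networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~7, 2018.
\bibitem{PJC} E.~Piovano, H.~Joudeh, and B.~Clerckx, ``Centralized and decentralized cache-aided interference management in heterogeneous parallel channels,'' arXiv:1812.01469, 2018.
\bibitem{SJTLD} K.~Shanmugam, M.~Ji, A.~M. Tulino, J.~Llorca, and A.~G. Dimakis, ``Finite-length analysis of caching-aided coded multicasting,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~10, 2016.
\bibitem{YCTC} Q.~Yan, M.~Cheng, X.~Tang, and Q.~Chen, ``On the placement delivery array design for centralized coded caching scheme,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~9, 2017.
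\bibitem{CWWC} M.~Cheng, H.~Wei, K.~Wan, and G.~Caire, ``A new construction structure on coded caching with linear subpacketization: Non-half-sum disjoint packing,'' arXiv:2501.11855, 2025.
\bibitem{WPCWC} J.~Wang, G.~Pang, M.~Cheng, J.~Wu, and X.~Cao, ``Coded caching with linear subpacketization via Hamming distance and linear codes,'' arXiv:2611.37824, 2026.
\bibitem{SZG} C.~Shangguan, Y.~Zhang, and G.~Ge, ``Centralized coded caching schemes: A hypergraph theoretical approach,'' arXiv:1608.03989, 2016.
\bibitem{STD} K.~Shanmugam, A.~M. Tulino, and A.~G. Dimakis, ``Coded caching with linear subpacketization is possible using Ruzsa--Szem\'eredi graphs,'' arXiv:1701.07115, 2017.
\bibitem{AMS} N.~Alon, A.~Moitra, and B.~Sudakov, ``Nearly complete graphs decomposable into large induced matchings and their applications,'' \emph{J. Eur. Math. Soc.}, vol.~15, pp.~1575--1596, 2013.
\bibitem{FLN} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky, ``Monotonicity testing over general poset domains,'' in \emph{Proc. ACM STOC}, 2002.
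\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna, ``On the communication and streaming complexity of maximum bipartite matching,'' in \emph{Proc. ACM-SIAM SODA}, 2012.
\bibitem{LE} E.~Lampiris and P.~Elia, ``Adding transmitters dramatically boosts coded-caching gains for finite file sizes,'' arXiv:1802.03389, 2018.
\bibitem{LS} E.~Lubetzky and U.~Stav, ``Nonlinear index coding outperforming the linear optimum,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~8, 2009.
\bibitem{FW} P.~Frankl and R.~M. Wilson, ``Intersection theorems with geometric consequences,'' \emph{Combinatorica}, vol.~1, no.~4, 1981.
\bibitem{Alon} N.~Alon, ``The Shannon capacity of a union,'' \emph{Combinatorica}, vol.~18, no.~3, 1998.
\bibitem{LVW} T.~Liu, V.~Vaikuntanathan, and H.~Wee, ``Conditional disclosure of secrets via non-linear reconstruction,'' in \emph{Proc. CRYPTO}, 2017.
\bibitem{GRW} A.~Golovnev, O.~Regev, and O.~Weinstein, ``The minrank of random graphs,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~11, 2018.
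\bibitem{CF} D.~Conlon and J.~Fox, ``Graph removal lemmas,'' arXiv:1211.3487, 2012.
\end{thebibliography}
\end{document}
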